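\documentclass[10pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\del{\partial}
\newcommand\delu{\underline{\partial}}
\newcommand\eps{\varepsilon}
\newcommand\ls{\lesssim}
\newcommand\K{\mathcal K}
\newcommand\N{\mathcal N}
\newcommand\A{\mathcal A}
\newcommand\D{\mathcal D}
\newcommand\dd{\mathsf d}
\newcommand\fa{\mathfrak a}
\newcommand\fc{\mathfrak c}
\newcommand\jr{\langle\rho\rangle}

\begin{document}
\title{Lorentz covariance and global existence for quasilinear systems of wave and Klein--Gordon equations in four space-time dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Lorentz covariance can replace the null condition. We consider quasilinear wave--Klein--Gordon systems whose components propagate in a common metric depending on the unknown. If the system is covariant and the massless fields have spin less than two, small localized data give global solutions, whatever the coefficients, the masses and the spins of the massive fields. With one massless symmetric two-tensor in addition, global existence with decay holds if and only if a single coefficient vanishes. No gauge condition or constraint is assumed. For the Einstein equations the coefficient can always be cancelled, so the stability of Minkowski space for a large class of matter models follows without computing the quadratic part of the Ricci tensor. The proof uses a grading by boost weight and weighted energies on hyperboloids.
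\end{abstract}
\tableofcontents

\section{Introduction}
We study the Cauchy problem in $\mathbb R^{1+3}$ for
\begin{equation}\label{sys}
g^{\alpha\beta}(w)\del_\alpha\del_\beta w-M^2w=F(w,\del w),\qquad w=(u,v).
\end{equation}
The constant diagonal matrix $M$ is zero on the wave components $u$ and positive on the Klein--Gordon components $v$. The functions $g$ and $F$ are smooth near $0$, and
\begin{equation}\label{hyp}
g(0)=\eta=\mathrm{diag}(-1,1,1,1),\qquad |F(w,\del w)|\le C(|v|+|\del w|)^2 .
\end{equation}
The prototype is the Einstein--Klein--Gordon system in wave coordinates.

Small solutions of quadratic wave equations can blow up \cite{J}. They are global under the null condition of Klainerman \cite{K2} and Christodoulou \cite{C}. Katayama \cite{Ka} and Ma \cite{Ma} extended this to wave--Klein--Gordon systems. The second work introduced the hyperboloidal foliation method, developed in \cite{LM1}. It imposes the null condition on the terms $\del u\,\del u$ and $u\,\del^2u$ of the wave equations and excludes $u\,\del^2v$. The prototype violates all three requirements.

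Without massive fields, much is known beyond the null condition. Alinhac \cite{Al} and Lindblad \cite{Li} treated scalar equations with a non-null term $u\,\del^2u$. Lindblad and Rodnianski \cite{LR1,LR2} found the weak null structure of the Einstein equations by computing their quadratic terms in a null frame. Keir \cite{Ke} proved global existence for wave systems with a hierarchical weak null structure, including the reduced Einstein equations without the gauge condition. With a massive field, the stability of Minkowski space is due to LeFloch and Ma \cite{LM3} and to Ionescu and Pausader \cite{IP}; see also Wang \cite{W}. These works use the gauge conditions and the particular structure of the Einstein equations. In the model problems of \cite{LM2,DW,MZ} the wave component propagates in the flat metric. We know of no published result in which Klein--Gordon fields are coupled to a non-null term $u\,\del^2u$ without a gauge condition.

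This leaves the question of why the equations of relativistic physics have a favourable structure, and which other equations share it. Our answer, for the class \eqref{sys}, is that the structure is forced by Lorentz covariance. Along an outgoing light ray, a derivative acts to leading order as multiplication by a null covector, which has weight $1$ under the boost along the ray. So fields of weights $k$ and $k'$ produce, through two derivatives, a field of weight $k+k'+2$. If all massless weights exceed $-2$, the interaction is strictly triangular. A component can act on itself only at weight $-2$, which first occurs at spin two. Boost weights are classical in relativity \cite{GHP}, and they underlie the notion of signature in \cite{CK}. Here they give a criterion for a whole class of equations.

The analytic task is to prove that this triangular structure suffices in the presence of masses, when the true light cones diverge from the flat ones and the scaling field cannot be commuted with the system. From \cite{K1,Ho,Ma} we take the energy on hyperboloids. From \cite{K1,LM2} we take the integration of the Klein--Gordon equation along rays, and from \cite{LM2} its combination with Kirchhoff's formula. The approximate optical function and the associated weight and Hardy inequality are adapted from \cite{Al,Li}. To combine these tools we measure the massive fields with an extra negative power of the optical function, and we separate the boost weights only near the light cone. An interpolation argument then shows that any polynomial bound on the top order energy is enough.

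Section \ref{pre} contains the tools, section \ref{main} the results, and section \ref{proof} the proof of global existence. Appendix \ref{app} proves that the condition is necessary.

\section{Preliminaries}\label{pre}
\subsection{Notation}
Greek indices run over $0,\dots,3$ and the indices $a,b$ over $1,2,3$. We put $\Box=-\del_t^2+\Delta$, $r=|x|$, $\omega=x/r$ and
$$q=t-r,\qquad s=\sqrt{t^2-r^2},\qquad \sigma=s/t,\qquad \K=\{q\ge1,\ s\ge2\}.$$
In $\K$ we have $q\le s\le t\le s^2$ and $q/t\le\sigma^2\le2q/t$. The level sets of $s$ in $\K$ are denoted by $\mathcal H_s$. We write $H=g-\eta$, and $H_1(w)$ for the linear part of $H$. Both $g$ and $H$ are evaluated on covectors.

We commute with the translations $\del_\alpha$ and the Lorentz fields $L_a=x^a\del_t+t\del_a$, $R_{ab}=x^a\del_b-x^b\del_a$. The sum of $|Zf|$ over all products $Z$ of at most $k$ of these fields is $|f|_k$. A multi-index $I$ denotes a product $Z^I$ with all translations on the left. Its order is $|I|$, the number of Lorentz fields in it is $b(I)$, and $f_I=Z^If$. By the commutation relations, $|\del^jf|_k\simeq\sum_{|I|\le k}|\del^jf_I|$.

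\subsection{Energy estimates}
Let $\delu_a=t^{-1}L_a$ and $\ell=(1,-x/t)=\sigma\,ds$. For a function $\phi$ and a mass $m\ge0$, put $G=g^{\alpha\beta}\del_\alpha\del_\beta\phi-m^2\phi$ and
$$J^\alpha=-g^{\alpha\beta}\del_\beta\phi\,\del_t\phi+\tfrac12\delta^\alpha_0\big(g(d\phi,d\phi)+m^2\phi^2\big).$$
Then
\begin{equation}\label{div}
\del_\alpha J^\alpha=-G\,\del_t\phi-\del_\alpha H^{\alpha\beta}\del_\beta\phi\,\del_t\phi+\tfrac12(\del_tH)(d\phi,d\phi).
\end{equation}
When $H=0$ we have $2J\cdot\ell=\sigma^2(\del_t\phi)^2+|\delu\phi|^2+m^2\phi^2$. Since $\del_a=\ell_a\del_t+\delu_a$, it follows that
\begin{equation}\label{coer}
J\cdot\ell\simeq\sigma^2|\del\phi|^2+|\delu\phi|^2+m^2\phi^2
\quad\text{if }\sigma^{-2}|H(\ell,\ell)|+\sigma^{-1}|H|\text{ is small}.
\end{equation}
We also use the dominant energy condition: for small $H$, we have $J\cdot\xi\ge0$ whenever $g(\xi,\xi)\le0$ and $g(\xi,dt)<0$.

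\subsection{Commutators}
Write $\dd w=(v,\del w)$ and $\dd w_I=(v_I,\del w_I)$. By \eqref{hyp} and Taylor's formula, $F$ is a quadratic form in $\dd w$ with coefficients smooth in $(w,\del w)$. Let $F_2$ be the symmetric bilinear form obtained by evaluating these coefficients at $0$. For a solution of \eqref{sys} put
$$G_I=(g^{\alpha\beta}\del_\alpha\del_\beta-M^2)w_I .$$
Superscripts $u$ and $v$ denote massless and massive parts.

\begin{lemma}\label{com}
Let $k=|I|$ and $b=b(I)$. Then $G_I=G_I^{\rm top}+G_I^{\rm low}+G_I^{\rm cub}$, as follows.

(i) For $k=0$, $G_I^{\rm top}=F_2(\dd w,\dd w)$ and $G_I^{\rm low}=0$. For $k\ge1$,
$$G_I^{\rm top}=2F_2(\dd w,\dd w_I)-H_1^{\alpha\beta}(w_I)\del_\alpha\del_\beta w-\sum H_1^{\alpha\beta}(\del_\nu w)\del_\alpha\del_\beta w_{I'} .$$
The sum is absent for $k=1$. Otherwise it runs over the translations $\del_\nu$ in $I$, and $I'$ is $I$ with that translation removed.

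(ii) $G_I^{\rm low}$ is a linear combination of terms of the forms
\begin{itemize}
\item[(a)] $\dd w_{I_1}\dd w_{I_2}$ with $|I_1|,|I_2|<k$;
\item[(b)] $w_{I_1}\del^2w_{I_2}$ with $|I_1|<k$ and $|I_2|\le k-2$;
\item[(c)] $w_{I_1}\del^2w_{I_2}$ with $|I_1|\le\min(1,k-1)$, $|I_2|=k-1$ and $b(I_2)<b$.
\end{itemize}
In all cases $|I_1|+|I_2|\le k$ and $b(I_1)+b(I_2)\le b$. In (b), if $I_1$ contains no translation, then $b(I_2)<b$.

(iii) $G_I^{\rm cub}$ is a sum of products of at least three factors $w_{I_l}$, $\del w_{I_l}$, $\del^2w_{I_l}$, with $\sum|I_l|\le k$ and coefficients smooth in $(w,\del w)$. Each product has either two factors $\dd w_{I_l}$ and no factor $\del^2w_{I_l}$, or exactly one factor $\del^2w_{I_l}$, with $|I_l|<k$.

Throughout, the factor carrying $\del^2$ is the component of $w$ whose equation is considered.
\end{lemma}
\begin{proof}
We have $G_I=Z^IF-[Z^I,H^{\alpha\beta}\del_\alpha\del_\beta]w$. Apply the Leibniz rule. The commutator of a Lorentz field with a translation is a translation, so each such commutator lowers both the order and the number of Lorentz fields by one.
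\end{proof}

\subsection{Frames and null conditions}
Let $\theta=dq=(1,-\omega)$ and $\bar\theta=(1,\omega)$, so that $|\ell-\theta|=|q|/t$. For $r\le2t$,
\begin{equation}\label{frame}
\del_\alpha f=\ell_\alpha\del_tf+O(|\delu f|),\qquad
\del_\alpha\del_\beta f=\ell_\alpha\ell_\beta\del_t^2f+O(t^{-1}|\del f|_1),
\end{equation}
and $|\delu f|\le t^{-1}|f|_1$. Since $\eta(\ell,\ell)=-\sigma^2$, we obtain in $\K$
\begin{equation}\label{second}
\Box f=-\sigma^2\del_t^2f+O(t^{-1}|\del f|_1),\qquad q|\del^2f|\ls|\del f|_1+t|\Box f| .
\end{equation}
The field $S=t\del_t+r\del_r$ equals $s\,d/ds$ along rays from the origin, and
\begin{equation}\label{scal}
S=\frac{s^2}t\del_t+\frac{x^a}tL_a,\qquad s^2\Box=-S(S+2)+\sum_aL_a^2-\sum_{a<b}R_{ab}^2 .
\end{equation}

Now let $w$ take values in a finite-dimensional real representation $\mathbb V$ of $SL(2,\mathbb C)$, the double cover of the connected Lorentz group. We call \eqref{sys} \emph{covariant} if $M$ commutes with the group and the maps $H_1$ and $F_2$ are equivariant. Let $\mathbb U=\ker M$. The \emph{spin} of $\mathbb U$ is the largest value of $j+j'$ among the irreducible constituents $(j,j')$ of its complexification.

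For $y,y'\in\mathbb V$ and $\omega\in\mathbb S^2$ define
$$\fa(y)=H_1(y)(\theta,\theta),\qquad Q(y,y')=F_2\big((0,\theta\otimes y),(0,\theta\otimes y')\big).$$
The classical null condition says that $\fa$ and $Q^u$ vanish on $\mathbb U$.

\begin{lemma}\label{grade}
Suppose that \eqref{sys} is covariant and that $\mathbb U$ has spin at most $2$. There is a finite decomposition $\mathbb V=\bigoplus_{j\in\mathbb Z}\mathbb V_j(\omega)$, whose projections $\Pi_j$ are smooth in $\omega$ and commute with $M$, such that
\begin{equation}\label{G}
\Pi_j\mathbb U=0\ \text{ for }j<0,\qquad \fa=\fa\circ\Pi_0,\qquad Q(\mathbb V_i,\mathbb V_j)\subset\mathbb V_{i+j}.
\end{equation}
If the spin of $\mathbb U$ is less than $2$, then $\Pi_0\mathbb U=0$.
\end{lemma}
\begin{proof}
Let $\Lambda_\tau$ be the boost with $\Lambda_\tau\theta=e^\tau\theta$ and $\Lambda_\tau\bar\theta=e^{-\tau}\bar\theta$. Its generator on $\mathbb V$ is linear in $\omega$ and diagonalizable. Its eigenvalues lie in $\frac12\mathbb Z$ and do not depend on $\omega$. On $\mathbb U$ their modulus is at most the spin. Let $\mathbb V_j$ be the eigenspace for $j/2-2$. The projections are polynomials in the generator, so they are smooth and commute with $M$. Equivariance gives
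$$\fa(y)=e^{2\tau}\fa(\Lambda_\tau y),\qquad \Lambda_\tau Q(y,y')=e^{2\tau}Q(\Lambda_\tau y,\Lambda_\tau y'),$$
and \eqref{G} follows.
\end{proof}

What remains of the null condition is
\begin{equation}\label{N}
Q^u(y,y)=0\qquad\text{for all }y\in\Pi_0\mathbb U .
\end{equation}
By rotation invariance it suffices to check it for one $\omega$.

\subsection{Decay estimates}
\begin{lemma}\label{kir}
Let $0<\gamma<1$ and $p=t+r$. Suppose that $\langle r\rangle|f|+\langle r\rangle^2|\del f|\le A$ at $t=2$, and that
$$|\Box f|\le A\,p^{-2+\gamma}\big(\langle q\rangle^{-5/4}+p^{-1}\big)$$
in the part $\{t\ge2\}$ of the backward light cone of a point of $\K$. Then $|f|\le C_\gamma At^{-1+\gamma}$ at this point.
\end{lemma}
\begin{proof}
By Kirchhoff's formula, the free part is bounded by $CAt$ times the mean of $\langle y\rangle^{-2}$ on $|y-x|=t-2$. This is at most $CAt^{-1}\log t$. The fundamental solution has one sign, so the inhomogeneous part is bounded by the radial solution with the majorant as source. D'Alembert's formula bounds that solution by
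$$\frac{CA}r\int_q^p\int_{-p'}^{p'}p'^{-1+\gamma}\big(\langle q'\rangle^{-5/4}+p'^{-1}\big)\,dq'dp'\ls\frac Ar\int_{t-r}^{t+r}p'^{-1+\gamma}dp'\le C_\gamma At^{-1+\gamma}.\qedhere$$
\end{proof}

\section{Main result}\label{main}
The main case is that of data supported in the unit ball; any compact support reduces to this by scaling. To include gravitational fields we also allow a tail. Given an integer $N_0$, an \emph{exterior solution of size $\eps$} is a smooth solution $w^*=(u^*,0)$ of \eqref{sys} in $\{t\ge2,\ q\le1\}$ such that
\begin{equation}\label{ext}
|\del^kw^*|\le\eps r^{-1-k}\quad(k\le N_0),\qquad g(w^*)(dq,dq)\le0\ \text{ on }q=1 .
\end{equation}
For example $w^*=0$ is one. Smooth data $(w_0,w_1)$ at $t=2$ are \emph{admissible of size $\eps$} if they agree for $r\ge1$ with those of such a $w^*$, and
$$\|w_0\|_{H^{N_0}(r<1)}+\|w_1\|_{H^{N_0-1}(r<1)}\le\eps .$$

\begin{theorem}\label{thm}
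There is a universal integer $N_0$ with the following property. Let \eqref{sys} be covariant and satisfy \eqref{hyp}. Suppose that the massless fields have spin less than $2$, or that they have spin $2$ and \eqref{N} holds. For every $\gamma>0$ there are $\eps_0,C>0$ such that admissible data of size $\eps\le\eps_0$ have a unique smooth solution on $[2,\infty)\times\mathbb R^3$. It equals $w^*$ for $q\le1$, and in $\K$
\begin{equation}\label{concl}
|u|_{10}+q^{3/4}|\del u|_{10}+t^{1/2}|v|_{10}\le C\eps t^{-1+\gamma},\qquad |v|\le C\eps t^{-3/2}.
\end{equation}
\end{theorem}

Suppose now that $\mathbb U$ consists of one symmetric two-tensor and fields of spin less than $2$. Then $\Pi_0\mathbb U$ is the line spanned by $e=\bar\theta\otimes\bar\theta$. By \eqref{G}, $Q^u(e,e)=\fc\,e$ for a real number $\fc$, and \eqref{N} says that $\fc=0$.

\begin{theorem}\label{sharp}
(i) For covariant systems \eqref{sys}--\eqref{hyp} with this field content, the conclusion of Theorem \ref{thm} holds if and only if $\fc=0$.

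(ii) The covariant system
\begin{equation}\label{bad}
\Box h_{\alpha\beta}=-\Gamma_\alpha\Gamma_\beta,\qquad\Gamma_\alpha=\del^\beta h_{\alpha\beta}-\tfrac12\del_\alpha h^\beta_\beta ,
\end{equation}
has $\fc=-4$. It has compactly supported data of size $\eps$ whose solutions blow up before time $e^{C/\eps}$.
\end{theorem}

As an application, consider the Einstein equations coupled to scalars $\varphi^i$ and Maxwell fields $\mathcal F^A=d\mathsf A^A$, with matter Lagrangian
$$-\tfrac12\mathsf G_{ij}(\varphi)\,d\varphi^i\!\cdot d\varphi^j-V(\varphi)-\tfrac14\mathsf I_{AB}(\varphi)\mathcal F^A\!\cdot\mathcal F^B-\tfrac14\mathsf J_{AB}(\varphi)\mathcal F^A\!\cdot{*\mathcal F^B}.$$
Here $\mathsf G$ and $\mathsf I$ are positive definite. We assume $V=O(|v|^2)$ and $\mathsf G^{ij}\del_jV=m_i^2\varphi^i+O(|v|^2)$, where $v$ consists of the scalars with $m_i>0$. We use wave coordinates and the gauge $g^{\alpha\beta}\del_\alpha\mathsf A_\beta=0$.

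\begin{corollary}\label{cor}
Consider small smooth data for this system which satisfy the constraints and the gauge conditions. Suppose that for $r\ge1$ they are the data of the Schwarzschild metric in wave coordinates, with small mass $\mathfrak m\ge0$ and $\varphi=\mathsf A=0$. Then the solution exists for all $t\ge2$ and obeys \eqref{concl}.
\end{corollary}
\begin{proof}
The reduced equations for $(g_{\alpha\beta}-\eta_{\alpha\beta},\mathsf A,\varphi)$ have the form \eqref{sys}--\eqref{hyp}. They are built by tensor contractions, hence covariant. The contracted Christoffel symbol $\widetilde\Gamma_\alpha$ has linear part $\Gamma_\alpha$. By Theorem \ref{sharp}(ii), adding a suitable multiple of $\widetilde\Gamma_\alpha\widetilde\Gamma_\beta$ to the equation for the metric makes $\fc=0$. The Schwarzschild metric solves the modified system, and it satisfies \eqref{ext} because $g(dq,dq)=\frac{r-\mathfrak m}{r+\mathfrak m}-\frac{r+\mathfrak m}{r-\mathfrak m}\le0$. So the modified system has a global solution. The local solution of the original system has $\widetilde\Gamma=0$, by the usual propagation of the gauge. It therefore coincides with this global solution, and extends with it.
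\end{proof}

\begin{remark}
Spin less than $2$ covers any number of scalars, spinors, vectors, two-forms and vector-spinors. The null condition fails in general for such fields, for example for $\Box\mathsf A_\alpha=(\del\cdot\mathsf A)\del_\alpha\phi$, $\Box\phi=(\del\cdot\mathsf A)^2$. The spin of the massive fields is unrestricted. For one massive scalar, Corollary \ref{cor} recovers the global existence theorem of \cite{LM3}.
\end{remark}

\begin{remark}
Covariance enters the proof only through Lemma \ref{grade}. So Theorem \ref{thm} holds for any system that has such a decomposition and satisfies \eqref{N}. The choice $\mathbb V_0=\mathbb V$ allows an arbitrary metric $g(w)$, with the null condition only on the terms $\del u\,\del u$ of the wave equations. This extends the theorem of \cite{Li} to wave--Klein--Gordon systems. When $M=0$, conditions \eqref{G} and \eqref{N} form a hierarchy of the kind treated in \cite{Ke}.
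\end{remark}

\begin{remark}
We do not treat the matrix-valued principal parts of \cite{Ma}, the semilinear terms $uv$ and $u\,\del v$ of \cite{DW,MZ}, or the general data at spatial infinity of \cite{IP}. No attempt is made to optimize $N_0$.
\end{remark}

\section{Proof of main result}\label{proof}
\subsection{Structure of the proof}
The proof is a bootstrap argument. Part one draws rough decay estimates from the assumptions. Part two constructs an approximate optical function. Parts three and four make the loss in the rough estimates arbitrarily small, first near the light cone and then inside it. Part five estimates the energy, and the last part closes the argument.

We use a small numerical constant $\delta>0$. The symbol $t^{\lambda+}$ means $t^{\lambda+C\delta}$ with a numerical $C$, independent of the system and of the number of derivatives. Finitely many such $C$ occur, and we fix $\delta$ so that always $C\delta\le1/100$. Then we fix an integer $n\ge110/\delta+7$, and put $N=2n-4$ and $N_0=N+3$.

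Let $\eps_1=K\eps$, with $K\ge1$ to be chosen. Implicit constants may depend on the system and on the fixed exponents below, but not on $K$, $\eps$ or the length of the bootstrap interval. We take $\eps_1$ small in terms of all these exponents.

\subsection{Part one -- Assumptions and rough estimates}
By \eqref{ext} and the domain of dependence property, $w=w^*$ for $q\le1$. In that region
\begin{equation}\label{out}
v=0,\qquad|\del^ju|_{N}\ls\eps r^{-1-j}\quad(j\le2),\qquad|\Box u|_N\ls\eps^2r^{-4}.
\end{equation}
The local theory gives $|w|_{N+1}\ls\eps$ for $t\le100$. Suppose that the solution exists in $\K\cap\{s\le s_1\}$ and satisfies there
\begin{equation}\label{boot}
\begin{gathered}
|u|_n+q^{1/2}|\del u|_n+t^{1/2}|v|_n\le\eps_1t^{-1+\delta},\\
|w|_{N-2}\le\eps_1t^9,\qquad|H(\ell,\ell)|\le\eps_1^{1/2}\sigma^2 .
\end{gathered}
\end{equation}
Until the last part, $\K$ denotes this truncated region.

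Put $z=(1+q^2)/r$, and define two neighbourhoods of the light cone,
$$\N=\{z\le1/8\}\subset\N'=\{z\le1/4\}.$$
They include points with $q<1$. In $\N'$ we have $t\simeq r$ and $\langle q\rangle\ls t^{1/2}$. In $\K\setminus\N$ we have $q\gtrsim t^{1/2}$.

\begin{lemma}\label{rough}
For $k\le n+7$ we have in $\K$
\begin{equation}\label{R}
|u|_k+q|\del u|_k+q^2|\del^2u|_k+t^{1/2}|v|_k\ls\eps_1t^{-1+},
\qquad |v|_k\ls\eps_1t^{-2+}\ \text{ in }\N' .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: interpolation.} For $n\le k\le N-3$ let
$$\mathcal M_k=\eps+\sup_\K t^{1-\delta-(k-n)\delta/10}\big(|u|_k+q^{1/2}|\del u|_k+t^{1/2}|v|_k\big).$$
By \eqref{boot} and the choice of $n$, $\mathcal M_n+\mathcal M_{N-3}\ls\eps_1$. For a commuting field $Z$, Taylor's formula gives
$$|Zf|\le2\tau^{-1}\sup|f|+\tau\sup|Z^2f|,$$
with suprema over an arc of parameter length $\tau$ of the flow of $Z$ or of $-Z$. Lorentz flows preserve $s$. For a translation we choose the direction in which $s$ decreases. If $t\ge10$ and $\tau\le1/10$, the arc stays in $\K\cup\{0<q\le1\}$, and $t$ and $q$ change by bounded factors along it. Taking $\tau=\lambda t^{-\delta/10}$ and using \eqref{out}, we get
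$$\mathcal M_k\ls\lambda^{-1}\mathcal M_{k-1}+\lambda\mathcal M_{k+1}\qquad(0<\lambda\le1/10).$$
By induction, $\mathcal M_k\le C_\lambda\mathcal M_n+\lambda\mathcal M_{k+1}$ for every $\lambda>0$. Hence all $\mathcal M_k\ls\eps_1$, and
\begin{equation}\label{R0}
|u|_{k+3}+q^{1/2}|\del u|_{k+3}+t^{1/2}|v|_{k+3}\ls\eps_1t^{-1+2\delta}\qquad(k\le n+7).
\end{equation}

\emph{Step 2: \eqref{R0} implies \eqref{R}.} We have $|F|_{k+2}\ls\eps_1t^{-2+}q^{-1}$, and so $|\Box u|_{k+2}\ls\eps_1t^{-2+}q^{-1/2}$. By \eqref{second}, $|\del^2u|_{k+2}\ls\eps_1t^{-1+}q^{-3/2}$. Using the equation again, $|\Box u|_{k+2}\ls\eps_1t^{-2+}q^{-1}$.

Let $f=u_I$ with $|I|\le k+1$. By \eqref{scal},
$$|S(s^2Sf)|=s^2|S(S+2)f|\ls\eps_1s^2t^{-1+}.$$
Integrate along a ray from the point where it enters $\K$, at which $|Sf|\ls\eps/t$. This gives $|Sf|\ls\eps_1t^{-1+}$. Since $q|\del f|\ls|Sf|+|f|_1$, we get $|\del u|_{k+1}\ls\eps_1t^{-1+}q^{-1}$. Then \eqref{second} gives the bound on $\del^2u$.

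Finally, the Klein--Gordon equation and \eqref{second} give $|v|_k\ls(\sigma^2+t^{-1+})|v|_{k+2}+|F|_k$. In $\N'$ we have $\sigma^2\ls t^{-1/2}$, which proves the last bound.
\end{proof}

By \eqref{frame}, \eqref{out} and \eqref{R}, in $\N'$ we have, for $|I|\le n+1$,
\begin{equation}\label{bad1}
\del_\alpha u_I=\theta_\alpha\del_tu_I+O(\eps_1t^{-2+}),\qquad
\del_\alpha\del_\beta u_I=\theta_\alpha\theta_\beta\del_t^2u_I+O(\eps_1t^{-2+}).
\end{equation}

\subsection{Part two -- The optical function}
In the coordinates $(r,q,\omega)$, the derivative in $r$ is $L=\del_t+\del_r$ and the derivative in $q$ is $\del_t$. Both commute with $\Pi_j$. Let $0\le\chi\le1$ be smooth, with $\chi(z)=1$ for $z\le1/8$ and $\chi(z)=0$ for $z\ge1/4$. Put
$$U_I=ru_I,\qquad Y_I=\del_tU_I,\qquad B=\tfrac12\chi(z)\fa(U),\qquad D=L-\frac Br\del_t ,$$
where the empty multi-index is omitted.

\begin{lemma}\label{tr}
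In $\N'$, for $|I|\le n+1$, we have $DY_I=-\frac r2G_I^u+O(\eps_1r^{-2+})$.
\end{lemma}
\begin{proof}
We use
$$r\Box u_I=-2LY_I+L^2U_I+r^{-1}\textstyle\sum R_{ab}^2u_I,\qquad L=t^{-1}(\omega^aL_a+q\del_t).$$
By \eqref{out} and \eqref{R}, the last two terms of the first identity are $O(\eps_1r^{-2+})$. Since $H=H_1(u)+O(\eps_1r^{-2+})$, \eqref{bad1} gives
$$rH^{\alpha\beta}\del_\alpha\del_\beta u_I=\fa(u)\del_tY_I+O(\eps_1r^{-2+}).$$
In $\N'\setminus\N$ we have $\langle q\rangle^2\simeq r$, so $(1-\chi)\fa(u)\del_tY_I=O(\eps_1r^{-2+})$ as well.
\end{proof}

By \eqref{out} and the last assumption in \eqref{boot}, $|B|\ls\eps_1^{1/2}\max(q,1)$. Along an integral curve of $D$ we have $dq/d\log r=-B$. Hence $d\log z/d\log r\le-1/2$, and $s^2=q(q+2r)$ increases while $q\ge1$. So a curve followed backwards from $\K\cap\N'$ stays where the solution is defined, and it reaches $z=1/4$. Define $\rho$ by
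$$D\rho=0\ \text{ in }\N',\qquad\rho=q\ \text{ outside }\N' .$$
The curve with label $\rho$ enters $\N'$ at $r=4\jr^2$, and $r\simeq\jr^2$ while it is in $\N'\setminus\N$. Set
$$\mu=\del_t\rho,\qquad\varrho=\max(\rho,1),\qquad\varpi=e^{\min(\rho,1)-1}.$$
When $w^*=0$, one has $\varrho=\rho$ and $\varpi=1$ in $\K$.

\begin{lemma}\label{opt}
In $\K\cap\N'$,
\begin{equation}\label{S0}
|\Pi_0Y|\ls\eps_1\jr^{-3/4},\qquad|\Pi_0\del_tY|\ls\eps_1\mu\jr^{-7/4},
\end{equation}
and the other components obey the same bounds with an extra factor $t^{C\eps_1}$. In $\K$,
\begin{gather}
t^{-C\eps_1}\le\mu,\ \varpi,\ \varrho/q\le t^{C\eps_1},\qquad|\del_t\mu|\ls\eps_1\mu^2\jr^{-7/4}\log t,\label{mu}\\
|d\rho-\mu\,dq|\ls\eps_1t^{-1+},\qquad|g(d\rho,d\rho)|\ls\eps_1\varrho\,t^{-3/2+},\label{eik}\\
|H(\ell,\ell)|\ls\eps_1\sigma^2.\label{Hll}
\end{gather}
\end{lemma}
\begin{proof}
At the entry point of a curve, \eqref{out} and \eqref{R} give $|Y|+\jr|\del_tY|\ls\eps_1\jr^{-3/4}$. Along the curve,
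\begin{equation}\label{err}
\int_{4\jr^2}^\infty r^{-2+}dr\ls\jr^{-7/4}.
\end{equation}
Lemma \ref{tr} and \eqref{bad1} give
\begin{equation}\label{asy}
DY=-\frac1{2r}Q^u(Y,Y)+O(\eps_1r^{-2+}).
\end{equation}
By \eqref{G} and \eqref{N}, $\Pi_0Q^u$ vanishes on $\mathbb U\times\mathbb U$. This proves the first bound in \eqref{S0}.

Up to errors supported in $\N'\setminus\N$,
$$\del_tB=\tfrac12\fa(\Pi_0Y)+O(\eps_1r^{-1/2+}),\qquad\del_t^2B=\tfrac12\fa(\Pi_0\del_tY)+O(\eps_1r^{-1+}).$$
Differentiating $D\rho=0$ gives $D\log\mu=r^{-1}\del_tB=O(\eps_1/r)$. This proves the bound on $\mu$, and shows that $\mu^{-1}\del_t$ commutes with $D$. Lemma \ref{tr} with $Z^I=\del_t$ now gives
$$D(\mu^{-1}\del_tY)=-r^{-1}Q^u(Y,\mu^{-1}\del_tY)+O(\eps_1r^{-2+}),$$
because the term $\frac1{2r}\fa(Y)\del_tY$ cancels against the derivative of $\mu^{-1}$. The second bound in \eqref{S0} follows.

For $j>0$, apply $\Pi_j$ to these two transport equations. By \eqref{G}, each quadratic term has either two factors of index less than $j$, or one factor of index $j$ and one of index $0$. Induction on $j$ and Gronwall's inequality give the bounds with $t^{C\eps_1}$.

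Next, $D(\mu^{-2}\del_t\mu)=(r\mu)^{-1}\del_t^2B=O(\eps_1r^{-1}\jr^{-7/4})$, which bounds $\del_t\mu$. Integrating \eqref{S0} in $t$ from $q=1$ gives $|\fa(U)|\ls\eps_1\max(q,1)$. This proves \eqref{Hll} in $\N'$; elsewhere it follows from \eqref{R}. It also shows that $\log\max(q,1)+\min(q,1)$ changes by $O(\eps_1\log r)$ along a curve. Thus $\varrho\varpi=t^{O(\eps_1)}q$ in $\K$. Since $\varpi\le1\le q$, and one of $\varrho,\varpi$ equals $1$, \eqref{mu} follows.

Finally $L\rho=\mu B/r$ and $D(R_{ab}\rho)=\mu r^{-1}R_{ab}B$, with $|B|+|R_{ab}B|\ls\eps_1t^{0+}$. This gives the first bound in \eqref{eik}. As $\eta(dq,dr)=-1$, it also gives
$$g(d\rho,d\rho)=\mu^2\big(H(\theta,\theta)-2B/r\big)+O(\eps_1t^{-2+}).$$
The right side is $O(\eps_1t^{-2+})$ in $\N$. Elsewhere it is $O(\eps_1t^{-1+})$, and there $q\gtrsim t^{1/2}$.
\end{proof}

\subsection{Part three -- Decay near the light cone}
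\begin{lemma}\label{zone}
For every $\gamma>0$ and $k\le n+1$, in $\K$,
$$q^{-1/4}|u|_k+q^{3/4}|\del u|_k+q^{3/2}|\del^2u|_{\max(k-1,0)}\ls\eps_1t^{-1+\gamma}.$$
\end{lemma}
\begin{proof}
Outside $\N$ this follows from \eqref{R}, so we work in $\K\cap\N'$. The bound on $|u|_k$ follows from that on $|\del u|_k$ by integration in $t$ from $q=1$. The case $k=0$ follows from Lemma \ref{opt} and \eqref{bad1}.

Let $k\ge1$, assume the lemma for $k-1$ and all exponents, and fix $\gamma$. We write $t^\iota$ for the losses coming from \eqref{mu} and from the induction hypothesis. The exponent $\iota$ can be made as small as we wish compared with $\gamma$.

Number the pairs $(b,j)$, with $0\le b\le k$ and $j$ ranging over $0,\dots,j_{\max}$, in lexicographic order by $i=1,2,\dots$. Put $\gamma_i=(1-2^{-i})\gamma$ and
$$X=\eps_1+\max_{|I|=k,\ j}\ \sup_{\K\cap\N'}r^{-\gamma_i}|y_{I,j}|,\qquad y_{I,j}=\frac{\varrho^{3/4}}{\mu\varpi}\Pi_jY_I,$$
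where $i$ is the number of $(b(I),j)$. Then $|\del u|_k\ls Xt^{-1+\gamma+\iota}q^{-3/4}$. Also
$$|\Box u|_{k-1}\ls|u|_{k-1}|\del u|_k+|\del u|_{k-1}^2+\eps_1t^{-3+}.$$
Hence \eqref{second} gives
\begin{equation}\label{two}
|\del^2u|_{k-1}\ls Xt^{-1+\gamma+\iota}q^{-3/2}.
\end{equation}
We claim that
\begin{equation}\label{claim}
|Dy_{I,j}|\ls\eps_1Xr^{-1+\gamma_i}+\eps_1\varrho^{3/4}r^{-2+}.
\end{equation}
The functions $\varrho$ and $\varpi$ are constant along $D$, and $D\log\mu=O(\eps_1/r)$. By Lemma \ref{tr} it remains to estimate $r\Pi_jG_I^u$. Cubic terms and terms with a massive factor contribute $O(\eps_1r^{-2+})$.

\emph{Top terms.} Up to the same error, $r^2G_I^{{\rm top},u}/r$ is $r^{-1}$ times a bounded combination of
$$Q^u(Y,Y_I),\qquad\fa(\Pi_0U_I)\del_tY,\qquad\fa(\Pi_0Y)Y_{I''},$$
where $Z^{I''}=\del_tZ^{I'}$ has the same $k$ and $b$ as $I$. The third term is acceptable by \eqref{S0}. So is the part $Q^u(\Pi_0Y,\Pi_jY_I)$ of the first. The rest of the first term involves $\Pi_{j'}Y_I$ with $j'<j$, with a coefficient $O(\eps_1t^\iota)$. It is acceptable because $\gamma_{i-1}+\iota<\gamma_i$.

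For the second term, let $i_0$ be the number of $(b(I),0)$. Integration in $t$ from $q=1$ gives
$$|\Pi_0U_I|\ls\eps+Xr^{\gamma_{i_0}}\int_{-\infty}^\rho\varpi\varrho^{-3/4}d\rho\ls\eps+Xr^{\gamma_{i_0}}\varpi\varrho^{1/4}.$$
For $j=0$ we multiply by the second bound in \eqref{S0}, which has no loss. For $j>0$ the loss $t^\iota$ is absorbed because $i_0<i$.

\emph{Lower terms.} By induction, the massless terms of types (a) and (b) are $O(\eps_1^2t^{-2+\iota}q^{-5/4})$. In type (c) we have $b(I_2)<b(I)$, so
$$|\del^2u_{I_2}|\ls Xt^{-1+\gamma_{i-1}+\iota}q^{-3/4}.$$
Take the product of this bound to the power $2/3$ and \eqref{two} to the power $1/3$. With $|u_{I_1}|\ls\eps_1t^{-1+\iota}q^{1/4}$ we get
$$|u_{I_1}||\del^2u_{I_2}|\ls\eps_1Xt^{-2+\frac23\gamma_{i-1}+\frac13\gamma+\iota}q^{-3/4}.$$
Since $\frac23\gamma_{i-1}+\frac13\gamma=\gamma_i-\frac132^{-i}\gamma$, this is acceptable, and \eqref{claim} is proved.

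Integrate \eqref{claim} from the last point where the curve entered $\K\cap\N'$. There $|y_{I,j}|\ls\eps_1$, by \eqref{R} or \eqref{out}. With \eqref{err} we get $X\ls\eps_1+\eps_1X$, so $X\ls\eps_1$. As $\gamma$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Part four -- Decay inside the light cone}
\begin{lemma}\label{int}
For every $0<\gamma<1$, in $\K$,
\begin{gather}
|u|_n+q^{3/4}|\del u|_n+q^{3/2}|\del^2u|_n+t^{1/2}|v|_n\ls\eps_1t^{-1+\gamma},\label{S1}\\
|v|+|\del v|+|\del^2v|\ls\eps_1t^{-3/2}.\label{S2}
\end{gather}
\end{lemma}
\begin{proof}
\emph{The Klein--Gordon equation along rays.} In $\N$ the bounds on $v$ follow from \eqref{R}. In $\K$ the function $z$ increases along rays from the origin, so a ray that has left $\N$ does not return. In $\K\setminus\N$ put $\zeta=\sigma^{-2}H(\ell,\ell)$. As $\sigma$ and $\ell$ are constant on rays, \eqref{scal} and \eqref{R} give
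$$|\zeta|+|S\zeta|\ls\sigma^{-2}|H|_1+t|\del H|\ls\eps_1t^{-1/2+}.$$
Let $f$ be a component of $v_I$, $|I|\le n$, with mass $m$, and let $\phi=s^{3/2}f$. A prime denotes $d/ds$ along the ray. By \eqref{frame}--\eqref{scal},
$$g^{\alpha\beta}\del_\alpha\del_\beta f=(1-\zeta)\Box f+O(t^{-3/2+}|f|_2)=-(1-\zeta)s^{-3/2}\phi''+O(t^{-3/2+}|f|_2).$$
Hence $|(1-\zeta)\phi''+m^2\phi|\ls s^{3/2}(|G_I^v|+\eps_1t^{-3+})$.

Differentiate $(1-\zeta)\phi'^2+m^2\phi^2$, use $\int|\zeta'|ds\ls\eps_1$, and multiply the resulting bound on $|\phi|+|\phi'|$ by the constant $\sigma^{-5/2}$. The ray enters $\K\setminus\N$ either at a time $t\le100$, or through the boundary of $\N$, where $\sigma\simeq t^{-1/4}$ and $|f|_1\ls\eps_1t^{-2+}$. In both cases $\sigma^{-5/2}(|\phi|+|\phi'|)\ls\eps_1$ at the entry point. By \eqref{scal}, $|\del f|\ls\sigma^{-1}|f'|+q^{-1}|f|_1$. We conclude that
\begin{equation}\label{ray}
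t^{3/2}(|v_I|+|\del v_I|)\ls\eps_1+\int t^{3/2}|G_I^v|\,dt ,
\end{equation}
where the integral is over the preceding part of the ray in $\K\setminus\N$.

In that region $|\dd w|_{n+2}\ls\eps_1t^{-3/2+}$. So Lemma \ref{com} gives
\begin{equation}\label{Gv}
|G_I^v|\ls\eps_1t^{-3+}+\sum|u_{I_1}||\del^2v_{I_2}| .
\end{equation}
Here $I_1$ contains no translation, $|I_1|+b(I_2)\le b(I)$, $b(I_2)<b(I)$ and $|I_2|<|I|$.

\emph{The wave equation.} Let $\gamma'=\gamma/n$. Lemma \ref{zone} with exponent $\gamma'/4$, together with \eqref{R}, gives for $|I|\le n$
\begin{equation}\label{Gu}
|\Box u_I|\ls\eps_1t^{-2+\gamma'/2}q^{-5/4}+\sum(|v_{I_1}|+|\del v_{I_1}|)(|v_{I_2}|+|\del v_{I_2}|),
\end{equation}
with $|I_1|+|I_2|\le n$ and $b(I_1)+b(I_2)\le b(I)$.

\emph{Induction on $b$.} We show that, for $|I|\le n$ and $b(I)=b$,
$$|v_I|+|\del v_I|\ls\eps_1t^{-3/2+b\gamma'},\qquad|u_I|\ls\eps_1t^{-1+\max(b,1/2)\gamma'}.$$
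For $b=0$ the sum in \eqref{Gv} is empty. So the first bound follows from \eqref{ray}, and the second from \eqref{Gu}, \eqref{out} and Lemma \ref{kir}.

For $b\ge1$, let $X_v$ and $X_u$ be the suprema of $t^{3/2-b\gamma'}(|v_I|+|\del v_I|)$ and of $t^{1-b\gamma'}|u_I|$ over $\K$ and these $I$. The sum in \eqref{Gv} is $\ls\eps_1(\eps_1+X_u)t^{-5/2+b\gamma'}$, so $X_v\ls\eps_1+\eps_1X_u$. The sum in \eqref{Gu} is $\ls\eps_1(\eps_1+X_v)t^{-3+b\gamma'}$, so $X_u\ls\eps_1+\eps_1X_v$. Hence $X_u+X_v\ls\eps_1$. Together with Lemma \ref{zone}, this proves the lemma.
\end{proof}

\subsection{Part five -- $L^2$ estimates}
Let $P_j$ be $\Pi_j(\omega)$ multiplied by a smooth function of $r/t$ which vanishes for $r/t\le1/2$ and equals $1$ for $r/t\ge3/4$. Then $P_j$ commutes with $M$, and $P_j=\Pi_j$ in $\N'$. For a component $\phi$ of mass $m\ge0$ put
$$\D\phi=|\del\phi|+\sigma^{-1}\big(|\delu\phi|+m|\phi|\big)+\big(q^{-1}+\mu\varrho^{-1}\big)|\phi| .$$
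By \eqref{frame},
\begin{equation}\label{bad2}
\del_\alpha\phi=\theta_\alpha\del_t\phi+O(\sigma\D\phi),\qquad\text{and}\quad\sigma\ls t^{-1/4}\ \text{ in }\K\cap\N' .
\end{equation}
Let $\Phi(\rho)=\int_{-\infty}^\rho\langle x\rangle^{-7/4}dx$, so that $0<\Phi<5$. Put $\Omega_0=s^{-\Phi(\rho)}\varpi^{-1}$.

\begin{lemma}\label{en}
Fix $0<\kappa\le1$ and $0\le p\le1$, and let $\Omega=s^{-\kappa}\varrho^{-p}\Omega_0$. Let $\phi$ be a component of $w_I$ or of $P_jw_I$, with $|I|\le N$, and let $G=g^{\alpha\beta}\del_\alpha\del_\beta\phi-m^2\phi$. Then
$$\sup_s\int_{\mathcal H_s}\Omega^2|\delu\phi|^2dx+\int_\K\Omega^2(\D\phi)^2\,\frac{dt\,dx}t\ls\eps^2+\int_\K\Omega^2(tG)^2\,\frac{dt\,dx}t .$$
\end{lemma}
\begin{proof}
\emph{Hardy inequalities.} Let $W=\Omega^2/t$, and let $h$ be $1/q$ or $\mu/\varrho$. Then $-\del_t\log(Wh)\ge h$. For $h=1/q$ this holds because $W$ decreases in $t$. For $h=\mu/\varrho$, the factors $\varpi^{-2}$ and $\varrho^{-1}$ contribute at least $h$. The factor $s^{-2\Phi}$ contributes at least $2\mu\jr^{-7/4}\log s$, which exceeds $|\del_t\mu|/\mu$ by \eqref{mu}.

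Integration by parts along a line $x=$ const now gives
$$\int Wh^2\phi^2dt\le2Wh\phi^2\big|_{\rm bottom}+4\int W(\del_t\phi)^2dt .$$
The bottom point lies on $\mathcal H_2$ or on the cone $q=1$. On the cone $Wh\phi^2\ls\eps^2r^{-3-\kappa+C\eps_1}$. So the bottom term has integral $O(\eps^2)$ in $x$.

\emph{Energy identity.} Write $\Omega=e^{-\psi(s,\rho)}$. Then $\psi_s\ge\kappa/s$ and $0\le\psi_\rho\ls\varrho^{-1}\log s$. We integrate
$$\del_\alpha(\Omega^2J^\alpha)=\Omega^2\big(\del_\alpha J^\alpha-2\psi_sJ\cdot ds-2\psi_\rho J\cdot d\rho\big)$$
between $\mathcal H_2$ and $\mathcal H_s$. The fluxes through $\mathcal H_2$ and through the cone are $O(\eps^2)$, by \eqref{out}. By \eqref{coer}, the flux through $\mathcal H_s$ controls the first term of the lemma, and
$$\psi_sJ\cdot ds\gtrsim\kappa t^{-1}\big(|\del\phi|^2+\sigma^{-2}|\delu\phi|^2+\sigma^{-2}m^2\phi^2\big).$$

By \eqref{eik}, $g(d\rho,dt)\le-\mu/2$. So the dominant energy condition applies to $d\rho+\lambda\,dt$ with $\lambda=|g(d\rho,d\rho)|/\mu$. This gives
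$$\psi_\rho J\cdot d\rho\ge-\psi_\rho\lambda J^0\ge-C\eps_1t^{-1}(\D\phi)^2 .$$

The terms of \eqref{div} containing $\del H$ are also $O(\eps_1t^{-1}(\D\phi)^2)$. Outside $\N$ this holds because $|\del H|\ls\eps_1t^{-3/2+}$. In $\N$, by \eqref{bad1} and \eqref{bad2}, they are bounded by $(|\fa(\del_tu)|+\eps_1\sigma t^{-1+})(\D\phi)^2$, and \eqref{S0} applies.

We add the Hardy inequalities, apply the Cauchy--Schwarz inequality to $G\del_t\phi$, and absorb the terms with a factor $\eps_1$.
\end{proof}

\begin{lemma}\label{top}
For $|I|\le N$ we have $\|\delu w_I\|_{L^2(\mathcal H_s)}\ls\eps s^7$.
\end{lemma}
\begin{proof}
For a $\mathbb V$-valued function $f$ put
$$[f]=|f^u|+\varrho^{-1/2}|f^v|,\qquad\A(f)=\D f^u+\varrho^{-1/2}\D f^v ,$$
where $\D$ is summed over components. With sums over $|I|=k$ and $b(I)=b$, define
\begin{align*}
\A_{k,b,\infty}&=\textstyle\sum\A(w_I),&\mathcal G_{k,b,\infty}&=\textstyle\sum[G_I],\\
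\A_{k,b,j}&=\varrho^{-1/4}\textstyle\sum\A(P_jw_I),&\mathcal G_{k,b,j}&=\varrho^{-1/4}\textstyle\sum\big[(g^{\alpha\beta}\del_\alpha\del_\beta-M^2)P_jw_I\big].
\end{align*}
Number the triples $(k,b,j)$ with $k\le N$, including $j=\infty$, in lexicographic order by $i=1,\dots,i_*$. Put $\kappa_i=i/(10i_*)$ and $\A^\infty=\sum_{k,b}\A_{k,b,\infty}$. We use \eqref{S1} with $\gamma=1/(40i_*)$. We claim that
\begin{equation}\label{src}
t\,\mathcal G_i\ls\eps_1\A_i+\eps_1t^{2\gamma}\sum_{i'<i}\A_{i'}+c_i\,t^{-1/5}\A^\infty,
\end{equation}
where $c_i=\eps_1$ if $j=\infty$, and $c_i=1$ otherwise. In each product of Lemma \ref{com}, all multi-indices but at most one have order at most $n-2$.

\emph{1. The commutator with $P_j$.} Since $P_j$ is homogeneous of degree $0$, we have $\eta(dP_j,\ell)=-t^{-1}SP_j=0$. Hence
$$t\,\big|g^{\alpha\beta}\del_\alpha\del_\beta(P_jf)-P_jg^{\alpha\beta}\del_\alpha\del_\beta f\big|\ls|\delu f|+|H||\del f|+t^{-1}|f|\ls\sigma\D f ,$$
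separately for the massless and massive parts. Also $\varrho^{-1/4}\sigma\ls t^{-1/5}$. This term occurs only for finite $j$.

\emph{2. Cubic terms.} If the highest factor is some $u_{I_l}$, it is at most $q\A^\infty$, and the other factors have product $\ls\eps_1t^{-2+}q^{-1/2}$. Otherwise the highest factor is $\ls\varrho^{1/2}\A^\infty$, and the others have product $\ls\eps_1t^{-2+}$. So $t|G_I^{\rm cub}|\ls\eps_1t^{-1/2+}\A^\infty$.

\emph{3. Lower terms.} By \eqref{S1} and \eqref{mu}, for $|I_l|\le n-2$,
$$t\varrho^{1/2}|\dd w_{I_l}|+t|w_{I_l}|+t(q+\varrho^{1/2})[\del^2w_{I_l}]\ls\eps_1t^{2\gamma}.$$
These three quantities are the coefficients that arise when the highest factor is $\dd w$, $\del^2w$ or $w$, respectively. That factor is controlled by some $\A_{k',b',\infty}$ with $(k',b')<(k,b)$. So $t[G_I^{\rm low}]$ is bounded by the second term of \eqref{src}.

\emph{4. Top terms whose factor of order zero is $v$, $\del v$ or $\del^2v$.} By \eqref{S2}, their contribution to $t[G_I]$ is
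$$\ls\eps_1t^{-1/2}(\varrho^{1/2}+q\varrho^{-1/2})\A_{k,b,\infty}\ls\eps_1(\varrho/t)^{1/4}\A_{k,b,\infty}.$$
Here we used $\varrho=q$ outside $\N'$, and \eqref{mu} with $q\ls t^{1/2}$ inside. For $j=\infty$ this is bounded by the first term of \eqref{src}. For finite $j$, after multiplication by $\varrho^{-1/4}$, it is bounded by the third.

\emph{5. Top terms whose factor of order zero is $\del u$ or $\del^2u$.} By \eqref{R}, their contribution to $t[G_I]$ is $\ls\eps_1t^{0+}q^{-1/2}\A^\infty$. Outside $\N$ this is $\ls\eps_1t^{-1/5}\A^\infty$. In $\N$ we use \eqref{bad1}, \eqref{bad2} and $|v_I|\ls\sigma\D v_I$. Up to errors of the same size, the terms become bounded combinations of
$$Q(\del_tu,\del_tw_I),\qquad\fa(\Pi_0u_I)\,\del_t^2u,\qquad\fa(\Pi_0\del_tu)\,\del_tw_{I''},$$
with $I''$ as in Lemma \ref{zone}. By \eqref{S1} and \eqref{mu},
\begin{equation}\label{coef}
t\varrho^{1/2}|\del_tu|+tq|\del_t^2u|\ls\eps_1t^{2\gamma}\varrho^{-1/4}.
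\end{equation}

For $j=\infty$, write $w_I=\sum P_{j'}w_I$, and likewise for $w_{I''}$. By \eqref{coef} the contribution is $\ls\eps_1t^{2\gamma}\sum_{j'<\infty}\A_{k,b,j'}$, as required.

For finite $j$, apply $\Pi_j$ and use \eqref{G}. The terms in which the factor of order zero has positive index involve only $\Pi_{j'}w_I$ with $j'<j$. By \eqref{coef} they are bounded by the second term of \eqref{src}. There remain
$$Q(\Pi_0\del_tu,\del_tP_jw_I),\qquad\fa(\Pi_0\del_tu)\,\del_tP_jw_{I''},\qquad\text{and, for }j=0,\quad\fa(P_0u_I)\,\Pi_0\del_t^2u .$$
By \eqref{S0}, $t\varrho^{1/2}|\Pi_0\del_tu|\ls\eps_1$ and $t|\Pi_0\del_t^2u|\ls\eps_1\mu/\varrho$. So these terms contribute $\eps_1\A_i$. This proves \eqref{src}.

Now let $x_i^2=\int_\K s^{-2\kappa_i}\Omega_0^2\A_i^2\,dt\,dx/t$, and $x=\sum x_i$. These numbers are finite because $\K$ is compact. Apply Lemma \ref{en} with $\kappa=\kappa_i$ and $p\in\{0,\frac14,\frac12,\frac34\}$. We have $t^{2\gamma}\le s^{\kappa_i-\kappa_{i'}}$ for $i'<i$, and $t^{-1/5}\le s^{\kappa_i-\kappa_{i'}}$ for all $i'$. Therefore \eqref{src} gives $x_i\ls\eps+\eps_1x$, first for the triples with $j=\infty$, and then for the others. Hence $x\ls\eps$.

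Lemma \ref{en} for $j=\infty$ now bounds the weighted integrals on $\mathcal H_s$ by $C\eps^2$. The weights $\Omega$ used there are at least $s^{-7}$.
\end{proof}

\subsection{Last part -- Bootstrap argument}
\begin{proof}[Proof of Theorem \ref{thm}]
In the coordinates $x$, the surface $\mathcal H_s$ is a ball of radius between $3/2$ and $s^2$, and the coordinate derivatives are $\delu_a=t^{-1}L_a$. Lemma \ref{top} and the ordinary Sobolev inequality give $|\delu w_I|\ls\eps s^7$ for $|I|\le N-2$. Integrating from the boundary of the ball, where \eqref{out} holds, we get
$$|w|_{N-2}\le C\eps t^9 .$$
Combine this with \eqref{S1} for $\gamma=\delta/2$:
$$|u|_n+q^{1/2}|\del u|_n+t^{1/2}|v|_n\le C\eps_1\min\big(t^{-1+\delta/2},K^{-1}t^{10}\big).$$
The constant $C$ does not depend on $K$. So for $K$ large, the first two assumptions in \eqref{boot} hold with $\eps_1/2$ in place of $\eps_1$. For $\eps$ small, \eqref{Hll} improves the third by a factor $1/2$.

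By the local theory, \eqref{boot} holds for $s_1$ close to $2$. As long as it holds, the surfaces $\mathcal H_s$ are spacelike for $g$, and on bounded intervals of $s$ the solution is bounded in $C^{N-2}$. The local existence theorem, applied on $\mathcal H_{s_1}$ continued slightly into $\{q<1\}$, extends the smooth solution beyond $s_1$. By continuity, \eqref{boot} holds for all $s_1$. The estimate \eqref{concl} follows from Lemma \ref{int}.
\end{proof}

\appendix
\section{Necessity of the condition}\label{app}
\begin{proof}[Proof of Theorem \ref{sharp}]
(i) Sufficiency is Theorem \ref{thm}. Let $\fc\ne0$. Fix a direction $\omega_0$, and let $e$ be the corresponding tensor. Choose $f\in C_c^\infty((1,3))$ with $\fc f'(2)=-2$. Take as data at $t=2$ those of the free wave
$$\eps\,r^{-1}\big(f(t-r)-f(t+r)\big)e .$$
They are supported in the unit ball. Suppose that for all small $\eps$ the solution is global and obeys \eqref{concl} with $\gamma=\delta$.

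Step 2 of Lemma \ref{rough}, Lemma \ref{tr} for $I=\emptyset$, and \eqref{asy} use only these bounds, and not \eqref{N}. So they hold with $\eps_1\simeq\eps$. Write $\fc\,\Pi_0Y=-y\,e$ on $\omega=\omega_0$. Then \eqref{asy} becomes
$$Dy=\frac{y^2}{2r}+E,\qquad|E|\le C\eps r^{-3/2}.$$
Choose $r_0$ large, independently of $\eps$, so that $\int_{r_0}^\infty Cr^{-3/2}dr\le1/2$. Follow the integral curve of $D$ from $(r,q)=(r_0,2)$. It stays in $\N$, since $|dq/dr|\ls\eps r^{-1+\delta}$. At its initial point $y=2\eps+O_{r_0}(\eps^2)\ge\eps$.

The function $\tilde y=y-\int_{r_0}^rE-\eps/2$ satisfies $\tilde y\le y$, $\tilde y(r_0)\ge\eps/2$ and $D\tilde y=y^2/(2r)$. So $\tilde y$ stays positive and $D\tilde y\ge\tilde y^2/(2r)$. It becomes infinite at a finite value of $r$, which is a contradiction.

(ii) For $\del h=\theta\otimes e$ we have $\Gamma=\eta(\theta,\bar\theta)\bar\theta=-2\bar\theta$. Thus $\fc=-4$.

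For the blow-up we integrate over planes, as in \cite{Z}. At $t=2$ take $h=0$ and $\del_th=\eps\varphi\,dt\otimes dt$, where $\varphi\ge0$ is smooth, supported in the unit ball, and positive at $0$. A bar denotes the integral over $(x^2,x^3)$. Let $\del_\pm=\del_t\pm\del_1$, and let the index $+$ denote contraction with $\del_+$. The component $h(\del_+,\del_-)$ cancels from $\Gamma_+$, and we find
$$-2\overline{\Gamma_+}=y_1+y_2,\qquad y_1=\del_-\overline{h_{++}},\qquad y_2=\del_+\big(\overline{h_{22}}+\overline{h_{33}}\big).$$
By \eqref{bad}, $\del_+y_1=\overline{\Gamma_+^2}\ge0$ and $\del_-y_2=\overline{\Gamma_2^2+\Gamma_3^2}\ge0$. Initially $y_1=\eps\bar\varphi$ and $y_2=0$. So $y_1$ and $y_2$ stay nonnegative.

On the plane $x^1=t-2$ the solution is supported in a disc of area at most $2\pi t$. By the Cauchy--Schwarz inequality, $\del_+y_1\ge y_1^2/(8\pi t)$ there. Hence no smooth solution exists beyond $t=2\exp\big(8\pi/(\eps\bar\varphi(0))\big)$.
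\end{proof}

\end{document}
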